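\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Law}{Law}

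\begin{document}
\title{Two common noises restore ergodicity of McKean--Vlasov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite-dimensional common noise of arbitrarily small intensity is shown to remove the phase transitions of McKean--Vlasov dynamics. In every dimension there are two explicit vector fields on the torus such that, for every smooth, uniformly elliptic McKean--Vlasov equation perturbed along them, the conditional law has a unique invariant measure and mixes exponentially fast. No convexity, gradient structure or smallness is assumed.

The proof has two ingredients. A path-by-path duality formula, based on rough paths, shows that variations of the noise span a dense set of directions in the space of measures. A compactness argument converts this qualitative fact into a Doeblin--Fortet inequality.

The method also covers a single additive common noise, when multistability is created by a generic analytic external potential. As a consequence, the particle approximations converge in law uniformly in time, also in the regime of phase coexistence.
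\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
In this paper, we study the long-time behaviour of a McKean--Vlasov SDE with common noise on the torus $\T^d=(\R/2\pi\mathbb Z)^d$, together with the equation for its conditional law,
\begin{subequations}
\begin{align}
\dd X_t&=b(X_t,\mu_t)\,\dd t+\sqrt{2a(X_t,\mu_t)}\,\dd W_t+\sum_{k=1}^m\xi_k(X_t)\circ\dd B^k_t,\qquad \mu_t=\Law(X_t\,|\,B),\label{SDE}\\
\dd\mu_t&=\big[D^2:(a(\cdot,\mu_t)\mu_t)-\nabla\cdot(b(\cdot,\mu_t)\mu_t)\big]\dd t-\sum_{k=1}^m\nabla\cdot(\xi_k\mu_t)\circ\dd B^k_t.\label{SPDE}
\end{align}
\end{subequations}
Here $W$ and $B$ are independent Brownian motions in $\R^d$ and $\R^m$, and $\xi_1,\dots,\xi_m$ are smooth vector fields. The solution of \eqref{SPDE} is a Markov process on the space $\cP$ of probability measures on $\T^d$.

Without common noise, \eqref{SPDE} is a nonlinear Fokker--Planck equation, which may have several stationary solutions \cite{Daw83,CGPS20}. The underlying particle system is then typically metastable, and the mean-field approximation breaks down at large times \cite{DGPS23}. In finite dimensions, non-degenerate noise of any intensity merges the stable states of an ODE into a single invariant measure. It is natural to ask whether \emph{finitely many} common Brownian motions can do the same on the infinite-dimensional space $\cP$. This question was taken up in \cite{Mai23,DTM24}. The positive answers known to us require either a special form of the interaction together with restrictions on the parameters, or a sufficiently strong noise. We show that neither is needed.

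The first obstacle is degeneracy. The noise in \eqref{SPDE} acts in only $m$ directions, and there may be arbitrarily many unstable ones. It is also multiplicative and loses a full derivative, which places it outside the hypoelliptic theories of \cite{HM11,GH19}. To see how it spreads, one has to solve the adjoint linearised equation with a terminal condition that depends on the whole path of $B$, so It\^o calculus does not apply. We overcome this with the method by which Gess, Gvalani and Hu \cite{GGH25} construct random dynamical systems for McKean--Vlasov SDEs. The noise is treated path by path, through rough paths and a Doss--Sussmann transformation, and two solutions are compared by testing their difference against a backward Kolmogorov equation. In \cite{GGH25} this duality provides a stability bound. Here we keep it as an exact identity and read off from it which perturbations of the measure can be produced by perturbing the noise.

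The second obstacle is that the information obtained in this way is purely qualitative: a certain random operator has dense range. We show that this suffices, by a weak compactness argument in which no Malliavin matrix is inverted.

The following is an informal version of the main result. For the precise statement see Theorem~\ref{thm:main} and Proposition~\ref{prop:two}.

\begin{theorem}\label{thm:informal}
For every $d\ge1$ there are two smooth vector fields $\xi_1,\xi_2$ on $\T^d$ with the following property. For all smooth coefficients $a,b$ with $a$ uniformly elliptic, and for every $\varepsilon>0$, equation \eqref{SPDE} driven by $\varepsilon\xi_1,\varepsilon\xi_2$ has exactly one invariant measure. This measure has full support in $\cP$, and the law of $\mu_t$ converges to it exponentially fast, uniformly in the initial condition.
\end{theorem}

\begin{remark}
Some condition on the vector fields is necessary. If they are constant and the equation is translation invariant, then $\mu_t$ is a random translate of the deterministic solution, and every orbit of stationary solutions carries its own invariant measure. We also note that the rate in Theorem~\ref{thm:informal} is not explicit, and that we do not treat the whole space $\R^d$ or degenerate $a$.
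\end{remark}

\subsection{Applications}
\subsubsection{Weakly interacting diffusions}
Equation \eqref{SPDE} is the limit of the empirical measure $\mu^N_t=\frac1N\sum_i\delta_{X^i_t}$ of the system
\begin{equation}\label{particles}
\dd X^i_t=b(X^i_t,\mu^N_t)\,\dd t+\sqrt{2a(X^i_t,\mu^N_t)}\,\dd W^i_t+\sum_{k=1}^m\xi_k(X^i_t)\circ\dd B^k_t,\qquad 1\le i\le N,
\end{equation}
where $B,W^1,\dots,W^N$ are independent.
\begin{corollary}[Theorem~\ref{thm:chaos}]
In the setting of Theorem~\ref{thm:informal}, for independent initial positions with law $\mu_0$, the laws of $\mu^N_t$ and $\mu_t$ are at distance $O(N^{-1/2})$ uniformly in time. For any initial positions, the law of $\mu^N_t$ is at distance $O(N^{-1/2}+e^{-ct})$ from the invariant measure, with $c>0$ independent of $N$.
\end{corollary}

\subsubsection{Aggregation-diffusion equations with additive common noise}
The case studied in \cite{Mai23,DTM24} is that of additive noise and of a phase transition caused by a non-convex external potential $V$. Its periodic counterpart is
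\begin{equation}\label{additive}
\dd X_t=-\nabla V(X_t)\,\dd t-(\nabla K*\mu_t)(X_t)\,\dd t+\sqrt{2\nu}\,\dd W_t+\sum_{k=1}^m\xi_k\,\dd B^k_t,\qquad \xi_k\in\R^d.
\end{equation}
\begin{corollary}[Theorem~\ref{thm:add}]
Let $V$ be analytic with non-vanishing Fourier coefficients, and let $m=1$ with $\xi_1$ having rationally independent coordinates. For every smooth even $K$ and every $\nu>0$, the conditional law in \eqref{additive} has finitely many ergodic invariant measures. It is exponentially mixing whenever the deterministic equation with $V=0$ has only one stationary solution.
\end{corollary}

\subsection{Overview of the existing literature}
For additive common noise on $\R^d$, Maillet \cite{Mai23} proved uniqueness of the invariant measure for convex confinement and in certain non-convex cases. Delarue, Tanr\'e and Maillet \cite{DTM24} obtained it when the interaction attracts strongly towards the conditional mean and the idiosyncratic noise is small, and Bao and Wang \cite{BW24} studied dimension one. On the torus of dimension $d\ge2$, Gess, Gvalani and Martini \cite{GGM26} showed that divergence-free transport noise enforces uniqueness if it is mixing and sufficiently strong. Infinite-dimensional noise was used in one space dimension in \cite{ABKO23,DH24}. Without common noise, synchronisation for the systems of \cite{GGH25} is studied in \cite{GGH26}, and uniform-in-time propagation of chaos on the torus in \cite{DT25}, under stability conditions on the limit.

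Besides \cite{GGH25}, we draw on the following ideas. The form of our gradient estimate, and its combination with irreducibility, are due to Hairer and Mattingly \cite{HM06,HM08}. That a dense range can replace quantitative bounds was shown for bounded noise in \cite{KNS20}; see also \cite{DP24}. Lie brackets are extracted from the roughness of the noise in \cite{HP13,FS13,GH19}, and the Lie algebra of a measure-valued SPDE appears already in \cite{Oco88}. The control of diffeomorphisms by finitely many vector fields is studied in \cite{AS22}.

\subsection{Organisation of the paper}
Section~\ref{sec:setup} fixes the notation and recalls what we need about rough flows. The assumptions and main results are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}. In Section~\ref{sec:appl} we construct the two vector fields of Theorem~\ref{thm:informal} and give a bistable example with additive noise.

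\section{Set up and preliminaries}\label{sec:setup}
We write $\|\cdot\|_r$ for the norm of $H^r=H^r(\T^d)$ and $\la\cdot,\cdot\ra$ for the pairing of distributions with functions. Fix an integer $s>d/2+3$, so that $H^s\subset C^3$. We equip $\cP$ with the dual metric
\[
\cD(\mu,\tilde\mu)=\|\mu-\tilde\mu\|_{-s}=\sup_{\|g\|_s\le1}\la\mu-\tilde\mu,g\ra .
\]
It metrises weak convergence, so $(\cP,\cD)$ is compact. Mollifying a Lipschitz test function gives $c\,\cD\le W_1\le C\,\cD^{1/s}$ for the usual Wasserstein distance $W_1$. Closed balls are denoted by $\mathsf B(\mu,r)$. For $\varphi:\cP\to\R$, we let $\Lip\varphi$ be the Lipschitz constant with respect to $\cD$ and $\osc\varphi=\sup\varphi-\inf\varphi$. For probability measures $\Gamma,\Gamma'$ on $\cP$ we set
\[
\cW(\Gamma,\Gamma')=\sup_{\Lip\varphi\le1}\int\varphi\,\dd(\Gamma-\Gamma').
\]
A vector field $\xi$ is identified with the operator $g\mapsto\xi\cdot\nabla g$, and $e^{t\xi}$ is its flow. For a diffeomorphism $\psi$ we write $\psi^*\xi=(D\psi)^{-1}\,\xi\circ\psi$.

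Fix $\alpha\in(1/3,1/2)$. The following facts are standard; see \cite[Chapters 10, 11, 13 and 17]{FV10} and \cite[Chapter 4]{Kun90}.
\begin{itemize}
\item[(R1)] For each geometric $\alpha$-H\"older rough path $\mathbf x$ on $[0,T]$, the equation $\dd y=\sum_k\xi_k(y)\,\dd\mathbf x^k$ generates a flow $\psi_t$ of smooth diffeomorphisms. For every $n$, the maps $\mathbf x\mapsto\psi$ and $\mathbf x\mapsto\psi^{-1}$ are continuous with values in $C([0,T];C^n)$.
\item[(R2)] The lift of every piecewise linear path lies in the support of the Stratonovich lift $\mathbf B$ of $B$. For $\mathbf x=\mathbf B$, the flow $\psi$ is almost surely the Stratonovich flow, and $\dd(f\circ\psi_t^{-1})=-\sum_k\xi_k(f\circ\psi_t^{-1})\circ\dd B^k_t$ for smooth $f$.
\item[(R3)] For $\mathbf x=\mathbf B$ and every smooth vector field $\xi$, uniformly on $\T^d$ and for $0\le r\le t\le1$,
\[
\psi_t^*\xi-\psi_r^*\xi=\sum_k\psi_r^*[\xi_k,\xi]\,(B^k_t-B^k_r)+O(|t-r|^{2\alpha}).
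\]
\end{itemize}
The last statement is the first-order expansion of a smooth function of $(\psi_t(x),D\psi_t(x))$, a pair which solves a rough differential equation and stays in a compact set. From now on $\psi$ is the flow driven by $\mathbf B$, and $T_tg=g\circ\psi_t$. We also need a weak form of true roughness \cite{FS13}.

\begin{lemma}\label{lem:rough}
Almost surely, for all rational $r\ge0$ and all $z\in\R^m\setminus\{0\}$,
\[
\limsup_{t\downarrow r}|z\cdot(B_t-B_r)|\,(t-r)^{-2\alpha}=\infty .
\]
\end{lemma}
\begin{proof}
Given $r$ and an open ball in $\R^m$, the sequence $2^{n/2}(B_{r+2^{-n}}-B_r)$ visits the ball infinitely often with positive probability, by Fatou's lemma. By Blumenthal's law this probability is one. Taking countably many balls, we see that almost surely every point of $\R^m$ is a limit point. Since $2\alpha>1/2$, the claim follows.
\end{proof}

\section{Main results}\label{sec:main}
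\subsection{The Markov semigroup}
\begin{assumption}\label{ass:coef}
The maps $\mu\mapsto a(\cdot,\mu)$ and $\mu\mapsto b(\cdot,\mu)$ are continuous from $\cP$ to $C^\infty(\T^d)$, and the matrix $a(x,\mu)$ is symmetric and positive definite. There is a continuous map $\mu\mapsto b'(\cdot,\cdot,\mu)\in C^\infty(\T^d\times\T^d)$ such that
\[
b(x,\tilde\mu)-b(x,\mu)=\la\tilde\mu-\mu,\bar b_{\mu,\tilde\mu}(x,\cdot)\ra,\qquad \bar b_{\mu,\tilde\mu}(x,y)=\int_0^1b'\big(x,y,\mu+r(\tilde\mu-\mu)\big)\,\dd r,
\]
and the same holds for $a$.
\end{assumption}
This covers all smooth pair and many-body interactions, and smooth functions of finitely many smooth moments. Since $\cP$ is compact, the ellipticity and all bounds on derivatives are uniform, and the coefficients are Lipschitz in $\mu$ with respect to $\cD$. We set
\[
\cL_\mu g=a(\cdot,\mu):D^2g+b(\cdot,\mu)\cdot\nabla g,\qquad
\cR_{\mu,\tilde\mu}g(y)=\big\la\tilde\mu,\bar a_{\mu,\tilde\mu}(\cdot,y):D^2g+\bar b_{\mu,\tilde\mu}(\cdot,y)\cdot\nabla g\big\ra,
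\]
so that
\begin{equation}\label{diff}
\la\tilde\mu,\cL_{\tilde\mu}g\ra-\la\mu,\cL_\mu g\ra=\la\tilde\mu-\mu,(\cL_\mu+\cR_{\mu,\tilde\mu})g\ra .
\end{equation}

\begin{definition}
Let $h:[0,\infty)\to\R^m$ be deterministic and continuous. A \emph{solution with control $h$} is a continuous adapted $\cP$-valued process such that, for all smooth $g$,
\begin{equation}\label{weak}
\dd\la\mu_t,g\ra=\Big\la\mu_t,\cL_{\mu_t}g+\sum_k\big(\tfrac12\xi_k^2g+h^k_t\xi_kg\big)\Big\ra\dd t+\sum_k\la\mu_t,\xi_kg\ra\,\dd B^k_t .
\end{equation}
A \emph{solution} of \eqref{SPDE} is a solution with control $0$.
\end{definition}

\begin{proposition}\label{prop:wp}
Under Assumption~\ref{ass:coef}, for each $\mu_0\in\cP$ there is a unique solution, and it is a measurable function of $B$. Evaluating this function at $B+\int_0^\cdot h$ gives the solution with control $h$. If $\mu$ is a solution and $\tilde\mu$ is a solution with control $h$, then
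\begin{equation}\label{L2}
\E\,\cD(\mu_t,\tilde\mu_t)^2\le C\Big(\cD(\mu_0,\tilde\mu_0)^2+\int_0^1|h_r|^2\,\dd r\Big),\qquad t\le1 .
\end{equation}
In particular, $P_t\varphi(\mu_0)=\E\varphi(\mu_t)$ defines a Markov semigroup with $\Lip(P_t\varphi)\le C\Lip\varphi$ for $t\le1$.
\end{proposition}

\subsection{Ergodicity under transport noise}
\begin{assumption}\label{ass:Lie}
The Lie algebra generated by $\xi_1,\dots,\xi_m$ is dense in $C(\T^d;\R^d)$.
\end{assumption}
This condition does not involve $a$ or $b$, and it is unchanged if the fields are multiplied by $\varepsilon>0$.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:coef} and~\ref{ass:Lie}, there are $c,C>0$ such that
\begin{equation}\label{gap}
\cW(\Gamma P_t,\Gamma'P_t)\le Ce^{-ct}\,\cW(\Gamma,\Gamma')
\end{equation}
for all $t\ge0$ and all probability measures $\Gamma,\Gamma'$ on $\cP$. There is a unique invariant measure $\Pi$, and its support is $\cP$.
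\end{theorem}

\subsection{Ergodicity under additive noise}
\begin{assumption}\label{ass:add}
The coefficients are $a=\nu\,\mathrm{Id}$ and $b=-\nabla V-\nabla K*\mu$, where $\nu>0$, $K$ is smooth and even, and $V$ is real analytic with $\hat V(k)\ne0$ for all $k\in\mathbb Z^d\setminus\{0\}$. The fields $\xi_k$ are constant, and their span contains a vector $\ell$ with rationally independent coordinates.
\end{assumption}

\begin{theorem}\label{thm:add}
Under Assumption~\ref{ass:add}, the semigroup $P_t$ has finitely many ergodic invariant measures. Suppose in addition that the uniform measure $\lambda$ is the only stationary solution of
\begin{equation}\label{free}
\partial_t\rho=\nu\Delta\rho+\nabla\cdot(\rho\,\nabla K*\rho).
\end{equation}
Then \eqref{gap} holds and there is a unique invariant measure $\Pi$.
\end{theorem}

\subsection{Uniform-in-time propagation of chaos}
\begin{theorem}\label{thm:chaos}
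Suppose that Assumption~\ref{ass:coef} and \eqref{gap} hold. Then the empirical measure of \eqref{particles} satisfies
\[
\cW\big(\Law(\mu^N_t),\Gamma P_t\big)\le C\Big(N^{-1/2}+e^{-ct}\,\cW\big(\Law(\mu^N_0),\Gamma\big)\Big)
\]
for all $N$, $t$ and $\Gamma$, with $c,C$ independent of these and of the initial positions.
\end{theorem}
The two statements of the introduction follow by taking $\Gamma=\delta_{\mu_0}$ and $\Gamma=\Pi$. In the first case we use that $\E\,\cD(\mu^N_0,\mu_0)^2\le C/N$ for independent samples.

\section{Proofs of the main results}\label{sec:proofs}
Assumption~\ref{ass:coef} is in force throughout. It is implied by Assumption~\ref{ass:add}.

\subsection{Proof of Proposition~\ref{prop:wp}}\label{sec:energy}
The coefficients of \eqref{SDE} are Lipschitz in the position and in the Wasserstein distance. Hence \eqref{SDE} has a unique strong solution \cite[Section 2.1]{CD18}, and by It\^o's formula its conditional law solves \eqref{weak} with $h=0$. The statement on controls follows from the Cameron--Martin theorem.

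For later use we prove \eqref{L2} in a more general form. We allow the equation for $\tilde\mu$ to contain an additional continuous $H^{-s}$-valued martingale, orthogonal to $B$, whose quadratic variation grows at rate at most $\gamma^2$. Put $\zeta=\tilde\mu-\mu$ and $M_k=-\nabla\cdot(\xi_k\,\cdot)$. Since $\cP$ is bounded in $H^{2-s}$, all coefficients in the equation for $\zeta$ are bounded in $H^{-s}$. By It\^o's formula, the drift of $\|\zeta\|_{-s}^2$ is at most
\[
2(\zeta,\cL_\mu^*\zeta)+2\big(\zeta,(\cL_{\tilde\mu}-\cL_\mu)^*\tilde\mu\big)+\sum_k\Big[(\zeta,M_k^2\zeta)+(M_k\zeta,M_k\zeta)+2h^k(\zeta,M_k\tilde\mu)\Big]+\gamma^2,
\]
where $(\cdot,\cdot)$ is the inner product of $H^{-s}$.

By G\r{a}rding's inequality, the first term is at most $-c\|\zeta\|_{1-s}^2+C\|\zeta\|_{-s}^2$. The second is at most $C\|\zeta\|_{-s}^2$, because the coefficients are Lipschitz in the measure. The operator $M_k$ is skew-symmetric on $H^{-s}$ up to a bounded operator, so the bracket is at most $C\|\zeta\|_{-s}(\|\zeta\|_{1-s}+|h|)$. The inequalities of Young and Gr\"onwall give
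\begin{equation}\label{L2gamma}
\E\|\zeta_t\|_{-s}^2\le C\Big(\E\|\zeta_0\|_{-s}^2+\int_0^1|h_r|^2\,\dd r+\gamma^2\Big),\qquad t\le1 .
\end{equation}
This yields \eqref{L2} and uniqueness, and the Markov property follows from uniqueness in the usual way.\qed

\subsection{Path-by-path duality}
Let $\mu$ be a solution with control $h$ and set $\rho_t=(\psi_t^{-1})_\#\mu_t$, so that $\la\mu_t,g\ra=\la\rho_t,T_tg\ra$. We apply the Stratonovich product rule to $\la\mu_t,f\circ\psi_t^{-1}\ra$. By (R2) the stochastic integrals cancel. Thus, almost surely and for all $f\in C^2$,
\begin{equation}\label{DS}
\frac{\dd}{\dd t}\la\rho_t,f\ra=\Big\la\rho_t,\,T_t\Big(\cL_{\mu_t}+\sum_kh^k_t\xi_k\Big)T_t^{-1}f\Big\ra .
\end{equation}
This is the Doss--Sussmann transformation of \eqref{weak}. We shall only consider countably many solutions at a time, and we fix a path $B$ for which (R1), (R3), Lemma~\ref{lem:rough} and \eqref{DS} hold. In this subsection and the next, constants may depend on the path.

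The operator $T_t\cL_{\mu_t}T_t^{-1}$ is uniformly elliptic on $[0,1]\times\T^d$, with coefficients in $C([0,1];C^\infty)$. By parabolic regularity and the strong maximum principle,
\begin{equation}\label{positive}
\mu_t\ \text{has a smooth, strictly positive density for every }t>0 .
\end{equation}
Given continuous curves $\mu,\tilde\mu:[0,1]\to\cP$ and $g\in H^s$, consider the backward equation
\begin{equation}\label{back}
-\partial_tv_t=T_t(\cL_{\mu_t}+\cR_{\mu_t,\tilde\mu_t})T_t^{-1}v_t,\qquad v_1=T_1g,
\end{equation}
and write $U^{\mu,\tilde\mu}_tg=T_t^{-1}v_t$. It is a deterministic equation once the path is fixed, so $g$ may depend on the path in any way.

\begin{lemma}\label{lem:dual}
\begin{itemize}
\item[(i)] Equation \eqref{back} has a unique solution $v\in C([0,1];H^s)\cap C^1([0,1];H^{s-2})$. It satisfies $\sup_t\|v_t\|_s+\|v_0\|_{s+1}\le C\|g\|_s$, with $C$ independent of the curves.
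\item[(ii)] If the curves $\mu^n,\tilde\mu^n$ converge uniformly to $\mu$, then $\sup_t\|U^{\mu^n,\tilde\mu^n}_t-U^{\mu,\mu}_t\|_{H^s\to H^s}\to0$.
\item[(iii)] If $\mu$ is a solution and $\tilde\mu$ is a solution with control $h$, then
\begin{equation}\label{duality}
\la\tilde\mu_1-\mu_1,g\ra=\la\tilde\mu_0-\mu_0,U^{\mu,\tilde\mu}_0g\ra+\sum_k\int_0^1h^k_t\,\la\tilde\mu_t,\xi_kU^{\mu,\tilde\mu}_tg\ra\,\dd t ,
\end{equation}
and $\sup_{t\le1}\cD(\mu_t,\tilde\mu_t)\le C\big(\cD(\mu_0,\tilde\mu_0)+\int_0^1|h_t|\,\dd t\big)$.
\end{itemize}
\end{lemma}
\begin{proof}
The operator $\cR_{\mu,\tilde\mu}$ is bounded from $H^s$ to $H^r$ for every $r$, and it depends continuously on $(\mu,\tilde\mu)$ in operator norm. Hence the operator in \eqref{back} satisfies G\r{a}rding's inequality in $H^r$ for every $r\ge s$, uniformly in time and in the curves. The variational theory \cite[Chapter 3]{LM72} gives a unique solution. With a source term $F$ added to \eqref{back}, it gives
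\begin{equation}\label{variational}
\sup_t\|v_t\|_r^2+\int_0^1\|v_t\|_{r+1}^2\,\dd t\le C\Big(\|v_1\|_r^2+\int_0^1\|F_t\|_{r-1}^2\,\dd t\Big).
\end{equation}
The time regularity in (i) follows from the equation. By \eqref{variational} with $r=s$, there is a time at which $\|v_t\|_{s+1}\le C\|g\|_s$. Restarting from this time with $r=s+1$ gives the bound on $v_0$.

For (ii), the difference of the two solutions has terminal value zero and a source of size $o(1)\|v_t\|_{s+1}$ in $H^{s-1}$, where $v$ belongs to the limiting curves. We conclude by using \eqref{variational} twice.

For (iii), equations \eqref{DS}, \eqref{diff} and \eqref{back} give
\[
\frac{\dd}{\dd t}\la\tilde\rho_t-\rho_t,v_t\ra=\sum_kh^k_t\la\tilde\mu_t,\xi_kT_t^{-1}v_t\ra ,
\]
and \eqref{duality} follows by integration. The last bound follows from (i) and the same identity on $[0,t]$.
\end{proof}

\subsection{The directions spanned by the noise}
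For a solution $\mu$, write $U_t=U_t^{\mu,\mu}$. Define $Ah\in H^{-s}$, for $h\in C([0,1];\R^m)$, by
\[
\la Ah,g\ra=\sum_k\int_0^1h^k_t\,\la\mu_t,\xi_kU_tg\ra\,\dd t .
\]
In view of \eqref{duality}, this is the first variation of $\mu_1$ with respect to the control.

\begin{lemma}\label{lem:dense}
Let Assumption~\ref{ass:Lie} or Assumption~\ref{ass:add} hold. For every $\mu_0\in\cP$, almost surely, the closure of the range of $A$ contains $\{Y\in H^{-s}:\la Y,1\ra=0\}$.
\end{lemma}
\begin{proof}
By the Hahn--Banach theorem, it suffices to show that any $g\in H^s$ which annihilates the range of $A$ is constant. Let $v$ solve \eqref{back} with $\tilde\mu=\mu$. For a smooth vector field $\xi$, define the continuous function
\[
Z^\xi_t=\la\mu_t,\xi U_tg\ra=\la\rho_t,\psi_t^*\xi\cdot\nabla v_t\ra ,
\]
and let $\mathfrak n$ be the linear space of those $\xi$ for which $Z^\xi\equiv0$ on $[0,1]$. By hypothesis, $\xi_1,\dots,\xi_m\in\mathfrak n$.

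\paragraph{Brackets.} By \eqref{DS}, $|\la\rho_t-\rho_r,f\ra|\le C|t-r|\|f\|_{C^2}$. By Lemma~\ref{lem:dual}(i), $v$ is bounded in $C^3$ and Lipschitz in time with values in $C^1$. Together with (R3), this gives
\[
Z^\xi_t-Z^\xi_r=\sum_kZ_r^{[\xi_k,\xi]}\,(B^k_t-B^k_r)+O(|t-r|^{2\alpha}).
\]
If $\xi\in\mathfrak n$, the left-hand side vanishes. By Lemma~\ref{lem:rough}, $Z_r^{[\xi_k,\xi]}=0$ for all $k$ and all rational $r\in[0,1)$, hence for all $r$ by continuity. Thus
\begin{equation}\label{bracket}
[\xi_k,\mathfrak n]\subset\mathfrak n\qquad\text{for all }k .
\end{equation}
The exceptional set of paths does not depend on $g$.

\paragraph{Transport noise.} By \eqref{bracket}, $\mathfrak n$ contains the Lie algebra generated by the $\xi_k$. At $t=1$, Assumption~\ref{ass:Lie} then gives $\la\mu_1,\xi\cdot\nabla g\ra=0$ for every continuous $\xi$. Taking $\xi=\nabla g$ and using \eqref{positive}, we find that $g$ is constant.

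\paragraph{Additive noise.} Here $\psi_t(x)=x+\beta_t$ with $\beta_t=\sum_k\xi_kB^k_t$, and the two operators in \eqref{back} act by
\[
\nu\Delta v-\big(\nabla V(\cdot+\beta_t)+\nabla K*\rho_t\big)\cdot\nabla v
\qquad\text{and}\qquad
y\mapsto-\la\rho_t,\nabla K(\cdot-y)\cdot\nabla v\ra .
\]
Write $\partial_\ell=\ell\cdot\nabla$. We have $\ell\in\mathfrak n$, and differentiating $Z^\ell_t=\la\rho_t,\partial_\ell v_t\ra$ in time gives
\[
0=\big\la\rho_t,\big(\partial_\ell\nabla V(\cdot+\beta_t)+\partial_\ell\nabla K*\rho_t\big)\cdot\nabla v_t\big\ra-\iint\partial_\ell\nabla K(x-y)\cdot\nabla v_t(x)\,\rho_t(\dd x)\rho_t(\dd y).
\]
The terms containing $K$ cancel, so $\partial_\ell\nabla V\in\mathfrak n$. By \eqref{bracket}, $\partial_\ell^n\nabla V\in\mathfrak n$ for all $n\ge1$.

The analytic function $y\mapsto\la\mu_1,\nabla V(\cdot+y)\cdot\nabla g\ra$ is therefore constant on the line $\R\ell$. This line is dense in $\T^d$, so the function is constant. Its Fourier coefficients are $\hat V(k)\la\mu_1,\nabla e^{\ii k\cdot x}\cdot\nabla g\ra$, so $\la\mu_1,\nabla f\cdot\nabla g\ra=0$ for every trigonometric polynomial $f$. Letting $f\to g$ in $C^1$, we conclude as before.
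\end{proof}

\subsection{The Doeblin--Fortet inequality}
\begin{proposition}\label{prop:DF}
Let Assumption~\ref{ass:Lie} or Assumption~\ref{ass:add} hold. For every $\eta>0$ there is $C_\eta$ such that, for all Lipschitz $\varphi$,
\[
\Lip(P_1\varphi)\le\eta\Lip\varphi+C_\eta\osc\varphi .
\]
\end{proposition}
\begin{proof}
Suppose that this fails for some $\eta$. Since $\Lip(P_1\varphi)\le C\Lip\varphi$, there are functions $\varphi_n$ with $\Lip\varphi_n=1$ and $\|\varphi_n\|_\infty\to0$, and measures $\mu^n_0\ne\tilde\mu^n_0$, such that
\begin{equation}\label{contra}
P_1\varphi_n(\tilde\mu^n_0)-P_1\varphi_n(\mu^n_0)\ge\eta\,\theta_n,\qquad\theta_n=\cD(\mu^n_0,\tilde\mu^n_0).
\end{equation}
In particular $\theta_n\to0$. Passing to a subsequence, we may assume that $\mu^n_0\to\mu_0$, and that the unit vectors $\zeta_n=(\tilde\mu^n_0-\mu^n_0)/\theta_n$ of $H^{-s}$ converge in $H^{-s-1}$ to some $\zeta\in H^{-s}$.

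Let $\mu,\mu^n,\tilde\mu^n$ be the solutions with these initial data. Let $h$ belong to the countable set $\mathcal H$ of $\R^m$-valued polynomials with rational coefficients, and let $\mu^{n,h}$ be the solution from $\mu^n_0$ with control $\theta_nh$. Define
\[
\Delta_n=\frac{\varphi_n(\tilde\mu^n_1)-\varphi_n(\mu^n_1)}{\theta_n},\qquad
\Delta^h_n=\frac{\varphi_n(\mu^{n,h}_1)-\varphi_n(\mu^n_1)}{\theta_n},\qquad
G^h_n=\frac{\cD(\tilde\mu^n_1,\mu^{n,h}_1)}{\theta_n}.
\]
By \eqref{L2}, all three sequences are bounded in $L^2(\Omega)$. Along a further subsequence, $\Delta_n$ converges weakly to some $\Delta$, and $\E\Delta\ge\eta$ by \eqref{contra}. We shall show that $\Delta=0$.

\paragraph{Step 1: $\Delta^h_n\to0$ weakly.} Let $F=\exp(\ii\int_0^1f\cdot\dd B)$ with $f\in L^2([0,1];\R^m)$. Since $\mu^{n,h}$ is obtained from $\mu^n$ by shifting $B$, the Cameron--Martin formula gives
\[
\E[F\Delta^h_n]=\E\Big[F\,\varphi_n(\mu^n_1)\,\frac{\mathcal E_n-1}{\theta_n}\Big],\qquad
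\mathcal E_n=\exp\Big(\theta_n\int_0^1h\cdot(\dd B-\ii f\,\dd t)-\frac{\theta_n^2}2\int_0^1|h|^2\,\dd t\Big).
\]
We have $\E|\mathcal E_n-1|\le C_{f,h}\theta_n$, so $|\E[F\Delta^h_n]|\le C_{f,h}\|\varphi_n\|_\infty\to0$. Such $F$ span a dense subspace of the square integrable functions of $B|_{[0,1]}$, and the claim follows.

\paragraph{Step 2: the limit of $G^h_n$.} By Lemma~\ref{lem:dual}(iii), the curves $\mu^n,\tilde\mu^n,\mu^{n,h}$ converge to $\mu$ uniformly on $[0,1]$, almost surely. Define $Y\in H^{-s}$ by $\la Y,g\ra=\la\zeta,U_0g\ra$. By \eqref{duality} and Lemma~\ref{lem:dual}(i) and (ii),
\[
\Big\|\frac{\tilde\mu^n_1-\mu^n_1}{\theta_n}-Y\Big\|_{-s}\le\|U_0^{\mu^n,\tilde\mu^n}-U_0\|_{H^s\to H^s}+\|\zeta_n-\zeta\|_{-s-1}\|U_0\|_{H^s\to H^{s+1}}\longrightarrow0 .
\]
In particular $\la Y,1\ra=0$. Likewise, \eqref{duality} gives $(\mu^{n,h}_1-\mu^n_1)/\theta_n\to Ah$ in $H^{-s}$, since the functions $\xi_kU_tg$ with $\|g\|_s\le1$ are bounded in $C^1$. Therefore $G^h_n\to\|Y-Ah\|_{-s}$ almost surely. By the $L^2$ bound, the convergence also holds in $L^1(\Omega)$.

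\paragraph{Step 3: conclusion.} As $\Lip\varphi_n=1$, we have $|\Delta_n-\Delta^h_n|\le G^h_n$. Integrating over an arbitrary event and using Steps 1 and 2, we obtain $|\Delta|\le\|Y-Ah\|_{-s}$ almost surely. This holds simultaneously for all $h\in\mathcal H$. Since $\mathcal H$ is dense in $C([0,1];\R^m)$, Lemma~\ref{lem:dense} shows that the infimum of the right-hand side over $\mathcal H$ is zero. Thus $\Delta=0$, which contradicts $\E\Delta\ge\eta$.
\end{proof}

We take $\eta=1/4$ and iterate, using that $P_t$ does not increase the oscillation. This gives a constant $C_0>0$ with
\begin{equation}\label{DFn}
\Lip(P_n\varphi)\le4^{-n}\Lip\varphi+C_0\osc\varphi\qquad\text{for all integers }n\ge1 .
\end{equation}

\begin{lemma}\label{lem:harris}
Suppose that \eqref{DFn} holds, and that for every $r>0$ there are an integer $n\ge1$, a number $p\in(0,1)$ and a measure $\bar\mu$ such that
\begin{equation}\label{reach}
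P_n\big(\mu,\mathsf B(\bar\mu,r)\big)\ge p\qquad\text{for all }\mu\in\cP .
\end{equation}
Then \eqref{gap} holds and there is a unique invariant measure.
\end{lemma}
\begin{proof}
Take $r=1/(16C_0)$. Each $P_n(\mu,\cdot)$ dominates $p$ times a probability measure on $\mathsf B(\bar\mu,r)$, so
\[
\osc(P_n\varphi)\le(1-p)\osc\varphi+2pr\Lip\varphi .
\]
Let $q=p/(2C_0)$, so that $2pr=q/4$, and set $\|\varphi\|_*=\osc\varphi+q\Lip\varphi$. With \eqref{DFn},
\[
\|P_n\varphi\|_*\le(1-p/2)\osc\varphi+(q/2)\Lip\varphi\le(1-p/2)\|\varphi\|_* .
\]
The seminorms $\|\cdot\|_*$ and $\Lip$ are equivalent because $\cP$ is bounded. Using Proposition~\ref{prop:wp} for intermediate times, we get $\Lip(P_t\varphi)\le Ce^{-ct}\Lip\varphi$, which is \eqref{gap}. For large $t$, the map $\Gamma\mapsto\Gamma P_t$ is a strict contraction of a complete metric space. Its fixed point is the unique invariant measure.
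\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\mathcal G$ be the group generated by the flows $e^{t\xi_k}$, $t\in\R$. Its closure $\bar{\mathcal G}$ under uniform convergence is stable under composition. Consider the smooth fields $\xi$ such that $e^{t\xi}\in\bar{\mathcal G}$ for all $t$. They form a Lie algebra, by the Trotter and commutator product formulas. By Gr\"onwall's inequality, a smooth uniform limit of such fields is again such a field. Hence, by Assumption~\ref{ass:Lie}, $\bar{\mathcal G}$ contains the flow of every smooth vector field.

\paragraph{Fast controls.} Each $\chi\in\mathcal G$ is the endpoint of the flow $(\chi_t)_{t\le1}$ driven by a piecewise linear path. For $\tau\in(0,1)$, let $E_{\chi,\tau}$ be the event that $\psi_t^{\pm1}$ is within $\tau$ of $\chi_{t/\tau}^{\pm1}$ in $C^2$ for all $t\le\tau$. It has positive probability by (R1) and (R2). On this event the coefficients in \eqref{DS} are bounded by a constant $C_\chi$ independent of $\tau$, so
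\[
\la\mu_\tau,g\ra=\la\rho_\tau,g\circ\psi_\tau\ra=\la\mu_0,g\circ\chi\ra+O\big(C_\chi\tau\|g\|_{C^2}\big).
\]
Consequently, after enlarging $C_\chi$,
\begin{equation}\label{fast}
P_\tau\big(\mu,\mathsf B(\chi_\#\mu,C_\chi\tau)\big)\ge\mathbb P(E_{\chi,\tau})>0\qquad\text{for all }\mu\in\cP .
\end{equation}

\paragraph{Mixing.} Given $\mu$, choose $z\in(0,2\pi)$ such that $\mu(\{x_j=z\})=0$ for all $j$. Let $f$ be a smooth periodic function which is negative on $(0,z)$ and positive on $(z,2\pi)$. The flow of $\sum_jf(x_j)\partial_j$ pushes $\mu$ to $\delta_0$ as $t\to\infty$.

Thus, for any $r>0$, the open sets $\{\mu:\cD(\chi_\#\mu,\delta_0)<r/2\}$, $\chi\in\mathcal G$, cover $\cP$. Select a finite subcover, and choose $\tau$ such that $C_\chi\tau\le r/2$ for each of its members. By \eqref{fast}, $\inf_\mu P_\tau(\mu,\mathsf B(\delta_0,r))>0$. Since $P_1=P_{1-\tau}P_\tau$, we obtain \eqref{reach} with $n=1$, and Lemma~\ref{lem:harris} applies.

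\paragraph{Support.} By \eqref{positive}, the support of $\Pi$ contains a measure $\mu$ with smooth positive density. Let $\pi$ be any measure with such a density. By Moser's theorem \cite{Mos65}, $\pi$ is the image of $\mu$ under the time-one map of a smooth time-dependent vector field. This map is a uniform limit of compositions of autonomous flows, so it lies in $\bar{\mathcal G}$.

Hence, for each $r>0$, there is $\chi\in\mathcal G$ such that $\{\mu':\cD(\chi_\#\mu',\pi)<r/2\}$ is a neighbourhood of $\mu$. This set has positive $\Pi$-measure. By \eqref{fast} and invariance, $\Pi(\mathsf B(\pi,r))>0$. Such $\pi$ are dense in $\cP$, which completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:add}}
\paragraph{Finitely many ergodic measures.} Distinct ergodic invariant measures $\Pi,\Pi'$ are mutually singular. Hence there is a Lipschitz function $0\le\varphi\le1$ with $\int\varphi\,\dd(\Pi-\Pi')\ge1/2$. By \eqref{DFn}, the averages $t^{-1}\int_0^tP_r\varphi\,\dd r$ have Lipschitz constant at most $C_0+o(1)$ as $t\to\infty$. By the ergodic theorem, they converge $\Pi$-almost everywhere to $\int\varphi\,\dd\Pi$, and likewise for $\Pi'$. The supports of $\Pi$ and $\Pi'$ are therefore at distance at least $1/(2C_0)$. As $\cP$ is compact, there are only finitely many ergodic measures.

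\paragraph{The equation without external potential.} Now assume that $\lambda$ is the only stationary solution of \eqref{free}, and let $S_t$ be the solution semigroup of \eqref{free} on $\cP$. The compact sets $S_t\cP$ decrease to a set $\mathcal A$ with $S_t\mathcal A=\mathcal A$. By parabolic regularity, $\mathcal A$ consists of positive densities and is compact in $C^\infty$. The free energy
\[
\nu\int\rho\log\rho+\frac12\int\rho\,(K*\rho)
\]
is continuous on $\mathcal A$ and strictly decreasing along non-stationary solutions. A minimiser on $\mathcal A$ is therefore stationary. So is a maximiser, since it has a preimage under $S_1$ in $\mathcal A$. Both equal $\lambda$, so the free energy is constant on $\mathcal A$, and $\mathcal A=\{\lambda\}$. Thus, given $r>0$, there is an integer $n\ge1$ with $S_n\cP\subset\mathsf B(\lambda,r/2)$.

\paragraph{Averaging.} Equation \eqref{DS} now reads
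\begin{equation}\label{moving}
\partial_t\rho=\nu\Delta\rho+\nabla\cdot\big(\rho\,(\nabla K*\rho+\nabla V(\cdot+\beta_t))\big).
\end{equation}
We claim that there is $R\ge1$ such that, for any continuous path $\beta$ with $\sup_{t\le n}|\beta_t-Rt\ell|\le1/R$, every $\cP$-valued solution of \eqref{moving} satisfies $\cD(\rho_n,\lambda)\le r$.

Otherwise there are paths $\beta^R$ and solutions $\rho^R$, with $R\to\infty$, which violate this. The $\rho^R$ are uniformly Lipschitz in time with respect to $\cD$, so a subsequence converges uniformly to a curve $\rho$. Since $k\cdot\ell\ne0$ for $k\ne0$, the Fourier series of $V$ shows that
\[
\int_{t_1}^{t_2}\nabla V(x+\beta^R_t)\,\dd t\to0\qquad\text{uniformly in }x,\ \text{for all }0\le t_1<t_2\le n .
\]
Approximating $\rho^R$ by curves that are piecewise constant in time, we see that the term containing $V$ disappears in the weak form of \eqref{moving}. Hence $\rho$ solves \eqref{free}, and $\rho_n\in\mathsf B(\lambda,r/2)$. This contradiction proves the claim.

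The event $\sup_{t\le n}|\beta_t-Rt\ell|\le1/R$ has positive probability, because $\ell$ lies in the span of the $\xi_k$. Moreover, $\mu_n$ is a translate of $\rho_n$, so $\cD(\mu_n,\lambda)=\cD(\rho_n,\lambda)$. This proves \eqref{reach} with $\bar\mu=\lambda$, and Lemma~\ref{lem:harris} applies.\qed

\subsection{Proof of Theorem~\ref{thm:chaos}}
By It\^o's formula, $\mu^N$ satisfies \eqref{weak} with $h=0$ and with the additional martingale
\[
g\mapsto\frac1N\sum_i\int_0^t\nabla g(X^i_r)\cdot\sqrt{2a(X^i_r,\mu^N_r)}\,\dd W^i_r .
\]
It is orthogonal to $B$, and its quadratic variation in $H^{-s}$ grows at rate at most $C/N$. We compare $\mu^N$ with the solution of \eqref{SPDE} started from $\mu^N_r$ at time $r$. By \eqref{L2gamma}, for $\tau\le1$ and every Lipschitz function $\phi$,
\[
\big|\E\phi(\mu^N_{r+\tau})-\E P_\tau\phi(\mu^N_r)\big|\le CN^{-1/2}\Lip\phi .
\]
Let $t_j=\min(j,t)$ and $\Lip\varphi\le1$. We apply this bound on $[t_j,t_{j+1}]$ with $\phi=P_{t-t_{j+1}}\varphi$ and sum over $j<t$. By \eqref{gap},
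\[
\big|\E\varphi(\mu^N_t)-\E P_t\varphi(\mu^N_0)\big|\le CN^{-1/2}\sum_{j<t}e^{-c(t-t_{j+1})}\le C'N^{-1/2}.
\]
One more application of \eqref{gap} replaces $\Law(\mu^N_0)$ by $\Gamma$.\qed

\section{Applications}\label{sec:appl}
\subsection{Two vector fields suffice}
Theorem~\ref{thm:informal} follows from Theorem~\ref{thm:main} and the next proposition.

\begin{proposition}\label{prop:two}
Let $\ell\in\R^d$ have rationally independent coordinates. Then Assumption~\ref{ass:Lie} holds for
\[
\xi_1=\sum_{j=1}^d\ell_j\partial_j,\qquad
\xi_2=\sum_{j=1}^d\Big(\sin x_j+\sin2x_j+\sum_{l\ne j}\sin\big((j+2)x_l\big)\Big)\partial_j .
\]
\end{proposition}
\begin{proof}
Let $\mathfrak g$ be the complexification of the generated Lie algebra, and put $z_j=e^{\ii x_j}$. Bracketing with $\xi_1$ multiplies the Fourier mode of frequency $k$ by $\ii k\cdot\ell$. These numbers are distinct, so $\mathfrak g$ contains each Fourier mode of $\xi_2$. That is, it contains $z_j^{\pm1}\partial_j$, $z_j^{\pm2}\partial_j$, and $z_l^{j+2}\partial_j$ for $l\ne j$. From
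\[
[z_j^n\partial_j,z_j^{n'}\partial_j]=\ii(n'-n)z_j^{n+n'}\partial_j,\qquad
[z_l^n\partial_l,z_l^{j+2}\partial_j]=\ii(j+2)z_l^{n+j+2}\partial_j\quad(l\ne j),
\]
we obtain $z_l^n\partial_j\in\mathfrak g$ for all $j,l$ and $n\in\mathbb Z$. Let $f$ be a monomial in the variables $z_l^{\pm1}$, $l\ne j$. Then
\[
[z_l^n\partial_j,z_j^{\pm1}f\partial_j]=\pm\ii\,z_l^nz_j^{\pm1}f\partial_j\quad(l\ne j),\qquad
[z_j^n\partial_j,z_j^{\pm1}f\partial_j]=\ii(\pm1-n)z_j^{n\pm1}f\partial_j .
\]
By induction, the first identity gives $z_j^{\pm1}f\partial_j\in\mathfrak g$ for every such $f$. The second then gives $z_j^nf\partial_j\in\mathfrak g$ for every $n$, since at least one choice of sign yields a non-zero coefficient. Thus $\mathfrak g$ contains all trigonometric polynomial vector fields, and we conclude by taking real parts.
\end{proof}

\subsection{A double-well model with additive noise}
We check that Theorem~\ref{thm:add} applies to systems which do have a phase transition. Let $d=m=1$, $\nu=1$, $\xi_1=\varepsilon$, and
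\[
K(x)=-\kappa\cos x,\qquad V(x)=-L\cos2x-\delta\sum_{k\ge1}e^{-k}\cos kx .
\]
\begin{proposition}
Let $1<\kappa<2$. If $L$ is large and $\delta>0$ is small, then the equation with $\varepsilon=0$ has at least three stationary solutions, whereas \eqref{gap} holds for every $\varepsilon>0$.
\end{proposition}
\begin{proof}
The density proportional to $\exp(-V(x)+\kappa y\cos x)$ is stationary for $\varepsilon=0$ precisely when the mean of $\cos x$ under it equals $y$. As $L\to\infty$ and $\delta\to0$, this mean converges to $\tanh(\kappa y)$, uniformly in $y\in[-1,1]$. Since $\kappa>1$, the intermediate value theorem provides three solutions.

For $V=0$, every stationary solution is a translate of a density proportional to $\exp(\kappa y\cos x)$, where $y\ge0$ and $y=I_1(\kappa y)/I_0(\kappa y)$ in terms of modified Bessel functions. Since $I_1(x)/I_0(x)\le x/2$ for $x\ge0$ and $\kappa<2$, this forces $y=0$. Finally, $V$ is analytic and $\hat V(k)\ne0$ for $k\ne0$, so Theorem~\ref{thm:add} applies.
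\end{proof}

\begin{thebibliography}{DGPS23}\small
\bibitem[ABKO23]{ABKO23} L. Angeli, J. Barr\'e, M. Kolodziejczyk, M. Ottobre. Well-posedness and stationary solutions of McKean--Vlasov (S)PDEs. \emph{J. Math. Anal. Appl.} 526 (2023).
\bibitem[AS22]{AS22} A. Agrachev, A. Sarychev. Control on the manifolds of mappings with a view to the deep learning. \emph{J. Dyn. Control Syst.} 28 (2022).
\bibitem[BW24]{BW24} J. Bao, J. Wang. Long time behavior of one-dimensional McKean--Vlasov SDEs with common noise. Preprint, 2024.
\bibitem[CD18]{CD18} R. Carmona, F. Delarue. \emph{Probabilistic Theory of Mean Field Games with Applications II}. Springer, 2018.
\bibitem[CGPS20]{CGPS20} J. A. Carrillo, R. S. Gvalani, G. A. Pavliotis, A. Schlichting. Long-time behaviour and phase transitions for the McKean--Vlasov equation on the torus. \emph{Arch. Ration. Mech. Anal.} 235 (2020).
\bibitem[Daw83]{Daw83} D. A. Dawson. Critical dynamics and fluctuations for a mean-field model of cooperative behavior. \emph{J. Stat. Phys.} 31 (1983).
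\bibitem[DGPS23]{DGPS23} M. G. Delgadino, R. S. Gvalani, G. A. Pavliotis, S. A. Smith. Phase transitions, logarithmic Sobolev inequalities, and uniform-in-time propagation of chaos for weakly interacting diffusions. \emph{Comm. Math. Phys.} 401 (2023).
\bibitem[DH24]{DH24} F. Delarue, W. Hammersley. Rearranged stochastic heat equation: ergodicity and related gradient descent on the space of probability measures. Preprint, 2024.
\bibitem[DP24]{DP24} Z. Dong, X. Peng. Ergodicity of the 2D Navier--Stokes equations with degenerate multiplicative noise. \emph{Acta Math. Appl. Sin. Engl. Ser.}
\bibitem[DT25]{DT25} F. Delarue, A. Tse. Uniform in time weak propagation of chaos on the torus. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 61 (2025).
\bibitem[DTM24]{DTM24} F. Delarue, E. Tanr\'e, R. Maillet. Ergodicity of some stochastic Fokker--Planck equations with additive common noise. Preprint, 2024.
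\bibitem[FS13]{FS13} P. Friz, A. Shekhar. Doob--Meyer for rough paths. \emph{Bull. Inst. Math. Acad. Sin.} 8 (2013).
\bibitem[FV10]{FV10} P. Friz, N. Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.
\bibitem[GGH25]{GGH25} B. Gess, R. S. Gvalani, S. Hu. Random dynamical systems for McKean--Vlasov SDEs via rough path theory. arXiv preprint, July 2025.
\bibitem[GGH26]{GGH26} B. Gess, R. S. Gvalani, S. Hu. Weak synchronisation for McKean--Vlasov SDEs. arXiv:2609.09100.
\bibitem[GGM26]{GGM26} B. Gess, R. S. Gvalani, A. Martini. Ergodicity for SPDEs driven by divergence-free transport noise. Preprint, 2026.
\bibitem[GH19]{GH19} A. Gerasimovi\v cs, M. Hairer. H\"ormander's theorem for semilinear SPDEs. \emph{Electron. J. Probab.} 24 (2019).
\bibitem[HM06]{HM06} M. Hairer, J. C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164 (2006).
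\bibitem[HM08]{HM08} M. Hairer, J. C. Mattingly. Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations. \emph{Ann. Probab.} 36 (2008).
\bibitem[HM11]{HM11} M. Hairer, J. C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. \emph{Electron. J. Probab.} 16 (2011).
\bibitem[HP13]{HP13} M. Hairer, N. S. Pillai. Regularity of laws and ergodicity of hypoelliptic SDEs driven by rough paths. \emph{Ann. Probab.} 41 (2013).
\bibitem[KNS20]{KNS20} S. Kuksin, V. Nersesyan, A. Shirikyan. Exponential mixing for a class of dissipative PDEs with bounded degenerate noise. \emph{Geom. Funct. Anal.} 30 (2020).
\bibitem[Kun90]{Kun90} H. Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.
\bibitem[LM72]{LM72} J.-L. Lions, E. Magenes. \emph{Non-Homogeneous Boundary Value Problems and Applications I}. Springer, 1972.
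\bibitem[Mai23]{Mai23} R. Maillet. A note on the long-time behaviour of stochastic McKean--Vlasov equations with common noise. Preprint, 2023.
\bibitem[Mos65]{Mos65} J. Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120 (1965).
\bibitem[Oco88]{Oco88} D. Ocone. Stochastic calculus of variations for stochastic partial differential equations. \emph{J. Funct. Anal.} 79 (1988).
\end{thebibliography}
\end{document}
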